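\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\hN{{\widehat N}}
\def\Sp{\mathrm{Sp}}
\newcommand{\up}[1]{{}^*\!#1}

\begin{document}

\title[Torelli groups and finite presentations]
{Torelli groups, finite presentations, and finite skeleta of Torelli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Torelli group of a surface of genus $g\geq 4$, closed or with one
puncture or boundary component, is shown to be {\it finitely presented}.
More generally, it is of type $F_{g-2}$, so Torelli space has the homotopy
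type of a complex with finite $(g-2)$-skeleton. For $k,n\geq2$, the $k$-th
Torelli group is finitely presented when $g\geq 6k-4$ and is of type $F_n$
when $g\geq (n+1)(2k-1)-1$. Finite presentability in genus three is not
decided.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g$ with a base point
$*$, and let $\Sigma_{g,1}$ be the complement of an open disk in it. Write
$\cM_g$, $\cM_{g,*}$ and $\cM_{g,1}$ for the mapping class groups of the
closed, pointed and bordered surface. Each acts on $H=H_1(\Sigma_g;\bZ)$
with image $\Sp(2g,\bZ)$, and the kernels $\cI_g$, $\cI_{g,*}$ and
$\cI_{g,1}$ are the {\it Torelli groups}. The {\it $k$-th Torelli group}
$\cI_{g,*}(k)$ is the kernel of the action on the largest $k$-step nilpotent
quotient of the fundamental group, and similarly in the other two cases. A
group is of {\it type $F_n$} if it has an Eilenberg--MacLane complex with
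finite $n$-skeleton. Thus $F_1$ means finitely generated and $F_2$ means
finitely presented.

Johnson \cite{J83} proved that the Torelli groups are finitely generated for
$g\geq3$, whereas $\cI_2$ is free of infinite rank by Mess \cite{Mess}.
Whether they are finitely presented is an old question, which has been open
for every $g\geq 3$ (see \cite{G3}). Morita and Penner \cite{MP} obtained
infinite presentations of all the groups $\cI_{g,*}(k)$ from the fat graph
complex, and Putman \cite{P09} gave another infinite presentation of $\cI_g$.
The higher Torelli groups are finitely generated in large genus by Ershov and
He \cite{EH} and Church, Ershov and Putman \cite{CEP}.

More is known about homology. Kassabov and Putman \cite{KP} showed that the
second homology of the Torelli group is finitely generated over
$\Sp(2g,\bZ)$, and Minahan and Putman \cite{MiP} that it has finite rank for
$g\geq5$. Gaifullin then proved that the $n$-th integral homology is finitely
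generated for $n\leq g-2$ \cite{G26}, and also for $n=2$, $g=3$ \cite{G3}.

In this paper, we prove that the three Torelli groups are of type $F_{g-2}$
(Theorem~\ref{th:main}). In particular, they are finitely presented for
$g\geq4$. We also prove that the $k$-th Torelli groups are of type $F_n$ for
$k,n\geq2$ and $g\geq(n+1)(2k-1)-1$ (Theorem~\ref{th:higher}). Each group
presented in \cite{MP} therefore has a finite presentation once the genus is
large enough.

Our starting point is Gaifullin's idea in \cite{G26}: control one
transvection by means of the complex of homologous curves, and then apply
Tavgen's theorem on bounded generation. This does not suffice for
presentations, because $\Sp(2g,\bZ)$ does not act on the set of relations. It
acts only up to errors, and two factorizations of one matrix into
transvections may give different results. The main step is to bound these
errors uniformly. We move the factorizations into a subsurface of genus three
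and compare them on disk-pushing subgroups. This step is modeled on the proof
that $K_2$ is central in the Steinberg group \cite[\S5]{Milnor}.

In $\S2$ we introduce tame subgroups of $\Sp(2g,\bZ)$, and in $\S3$ we reduce
the main theorem to the tameness of $\Sp(6,\bZ)$. The proof of finite
presentability is completed in $\S4$. A complex of subsurfaces is constructed
in $\S5$ and used in $\S6$ to treat the higher skeleta. The higher Torelli
groups are the subject of $\S7$, and $\S8$ describes what remains open.

\section{Lifts and tame subgroups}

Put $\Sigma=\Sigma_{g,1}$, $G=\cM_{g,1}$, $I=\cI_{g,1}$ and
$Q=\Sp(2g,\bZ)$. The groups $G$ and $Q$ are of type $F_\infty$. For
$A\leq Q$, let $G_A$ be the preimage of $A$ in $G$. In $\S\S2$--$6$ we carry
out one step of an induction, so we assume that
$$
2\leq n\leq g-2\quad\text{and}\quad I\text{ is of type }F_{n-1}.
$$
Let $Y$ be the finite $(n-1)$-skeleton of a $K(I,1)$, and set
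$$
F=\pi_1(Y),\qquad N=\ker\bigl(\pi_{n-1}(Y)\to\pi_{n-1}K(I,1)\bigr).
$$
If $n=2$, then $F$ is free and $I=F/N$. If $n\geq3$, then $F=I$ and
$N=\pi_{n-1}(Y)$ is the module of $(n-1)$-cycles in the universal cover.

A {\it submodule} is an $F$-invariant subgroup of $N$; for $n=2$, this means
a normal subgroup of $F$ contained in $N$. A subset of $N$ is {\it small} if
it lies in a finitely generated submodule. To show that $I$ is of type $F_n$,
it suffices to show that $N$ is small. Fix finitely generated submodules
$M_1\subset M_2\subset\cdots$ with union $N$. ``For large $M$'' will mean for
all $M$ containing some fixed $M_r$.

A {\it lift} of $\gamma\in G$ is a based map $Y\to Y$ inducing conjugation by
$\gamma$ on $I$. Lifts exist and take small sets to small sets. The action of
$f\in F$ on $\pi_{n-1}(Y)$ is induced by a lift of the image of $f$ in $I$. A
homotopy between two lifts of $\gamma$ uses only finitely many $n$-cells, so
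\begin{equation}\label{eq:agree}
\text{two lifts of $\gamma$ agree on $\pi_{n-1}(Y)$ modulo some $M_r$.}
\end{equation}

\begin{definition}
Let $A\leq Q$ be finitely generated. A {\it system} for $A$ is a finite set
$\Phi$ of lifts whose images in $Q$ generate $A$ as a monoid. Let $M^\Phi$ be
the smallest $\Phi$-invariant submodule containing $M$. We call $A$
{\it tame} if $M^\Phi$ is small whenever $M$ is small.
\end{definition}

\begin{lemma}\label{lem:basic}
Tameness does not depend on $\Phi$, and it passes to finitely generated
subgroups and to conjugates. If $A_1,A_2$ are tame and $A_2$ normalizes
$A_1$, then $A_1A_2$ is tame.
\end{lemma}

\begin{proof}
By \eqref{eq:agree}, a lift with image in $A$ agrees modulo some $M_r$ with a
word in $\Phi$ followed by an element of $F$. It therefore preserves every
large $\Phi$-invariant submodule. This proves independence of $\Phi$ and the
claim about subgroups.

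Let $\psi,\psi'$ be lifts of $\gamma,\gamma^{-1}$, and let $M$ be small and
$\Phi$-invariant. Since $\psi\psi'$ and $\psi'\psi$ agree with the identity
modulo some $M_r$, the submodule $\{z\in N:\psi'(z)\in M\}$ is small, and for
large $M$ it is invariant under $\psi\Phi\psi'$. It contains any given small
set once $M$ is large. Thus conjugates of $A$ are tame.

Finally, let $\Phi_1,\Phi_2$ be systems for $A_1,A_2$. For
$\varphi\in\Phi_1$ and $\psi\in\Phi_2$, there are $f\in F$ and a word $\omega$
in $\Phi_1$ with $\psi\varphi\equiv f\omega\psi$ modulo a fixed $M_r$. If
$M\supset M_r$ is small and $\Phi_2$-invariant, then induction on the length
of words in $\Phi_1$ shows that the small submodule $M^{\Phi_1}$ is again
$\Phi_2$-invariant.
\end{proof}

We express uniform bounds by ultrapowers. Fix a nonprincipal ultrafilter on
$\mathbb N$. For a set $Z$, let $\up Z$ be the set of sequences in $Z$ modulo
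agreement at almost all indices; it contains $Z$ as the constant sequences.
Put
$$
N_\infty=\bigcup_r\up{M_r},\qquad \hN=\up N/N_\infty,
$$
and let $\Omega$ be the set of $\up F$-orbits in $\hN$. A set $Z\subset N$ is
small if and only if $\up Z\subset N_\infty$, since otherwise one can choose
$z_i\in Z-M_i$ for every $i$.

Let $B$ be a finitely presented group with a homomorphism to $G$ whose image
in $Q$ is tame. Choose lifts for the generators of $B$ and their inverses. By
\eqref{eq:agree}, these define an action of $B$ on $\pi_{n-1}(Y)/M$ for a
cofinal family of small submodules $M$. Taking ultrapowers and passing to the
limit gives an action
$$
\rho:\up B\to\mathrm{Aut}\bigl(\up{\pi_{n-1}(Y)}/N_\infty\bigr)
$$
which preserves $\hN$. Again by \eqref{eq:agree}, it is independent of the
choices and natural in $B$. In the same way, a finitely presented tame group
$A\leq Q$ acts on the set of $F$-orbits in $N/M$, so $\up A$ acts on $\Omega$.
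These actions are compatible with $\rho$ and with inclusions of subgroups.

\begin{lemma}\label{lem:crit}
Suppose that a subgroup $A\leq Q$ is a product $A_1\cdots A_k$ of finitely
presented tame subgroups. Assume that whenever $a_1\cdots a_l=1$ in $\up A$,
with each factor in some $\up{A_j}$, the composite of the actions of the
factors on $\Omega$ is the identity. Then $A$ is tame.
\end{lemma}

\begin{proof}
Choose systems $\Phi_j$ for the $A_j$, with union $\Phi$. For each $a\in A$,
choose a lift $\varphi_a=\omega_1\cdots\omega_k$ with image $a$, where
$\omega_j$ is a word in $\Phi_j$, and take $\varphi_1$ to be the identity. If
$M$ is small, then $k$ applications of tameness show that the submodule $M'$
generated by all the $\varphi_a(M)$ is small.

Let $\varphi\in\Phi$ have image $s\in A$. We claim that there is an $r$ such
that, for all $a\in A$ and $z\in N$, the elements $\varphi\varphi_a(z)$ and
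$\varphi_{sa}(z)$ lie in the same $F$-orbit of $N/M_r$. Otherwise choose a
counterexample $(a_i,z_i)$ for $r=i$. We then have two factorizations of
$(sa_i)\in\up A$ which act differently on the class of $(z_i)$ in $\Omega$,
contrary to the hypothesis.

Take one $r$ for all $\varphi\in\Phi$. If $M\supset M_r$, then the claim shows
that $M'$ is $\Phi$-invariant, and so $M^\Phi\subset M'$ is small.
\end{proof}

For $n\geq3$ there is a homological description of tameness, in the spirit of
Bieri and Eckmann \cite{BE}. For a group $\mathcal G$, let $E(\mathcal G)$ be
the standard resolution, with $E_q(\mathcal G)=\bZ[\mathcal G^{q+1}]$. For a
subgroup $\Delta\leq\mathcal G$, put
$$
K(\Delta)=\up{(\bZ\Delta)}\otimes_{\bZ\Delta}E(\mathcal G)
\ \subset\ \up{E(\mathcal G)}.
$$
This consists of the sequences of chains which together involve only finitely
many $\Delta$-orbits of simplices. We take $\mathcal G=G$ unless otherwise
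stated. The group $\up\Delta$ acts on the left, and
$\gamma K(\Delta)=K(\gamma\Delta\gamma^{-1})$ for $\gamma\in\mathcal G$.

The homology of $K(\Delta)$ is $H_*(\Delta;\up{(\bZ\Delta)})$. Ultrapowers are
exact, and tensoring a finitely generated free module with
$\up{(\bZ\Delta)}$ gives its ultrapower. Hence if $\Delta$ is of type $F_m$
with $m\geq1$, then
\begin{equation}\label{eq:acyclic}
H_0K(\Delta)=\up\bZ,\qquad H_qK(\Delta)=0\quad(0<q<m).
\end{equation}

\begin{lemma}\label{lem:hom}
Let $n\geq3$, and let $A\leq Q$ be of type $F_\infty$. Then
$H_{n-1}K(I)=\hN$, and the map $\hN\to H_{n-1}K(G_A)$ is onto. It is bijective
if and only if $A$ is tame. In that case, for any finitely presented group $B$
mapping to $G_A$, the left action of $\up B$ on $H_{n-1}K(G_A)$ is $\rho$.
\end{lemma}

\begin{proof}
Put $V=\up{(\bZ G_A)}$. Computing with the cellular resolution for $I$, we find
$H_0(I;V)=\up{(\bZ A)}$, $H_q(I;V)=0$ for $0<q<n-1$, and
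$$
H_{n-1}(I;V)=\varinjlim_r\up{\bigl(\bZ G_A\otimes_{\bZ I}N/M_r\bigr)}.
$$
By \eqref{eq:acyclic} for $A$ and the Hochschild--Serre spectral sequence,
$H_{n-1}K(G_A)$ is the group of $A$-coinvariants of this module.

Let $\Phi$ be a system for $A$, where $\varphi\in\Phi$ is a lift of
$\gamma_\varphi$. The image of $\varphi$ in $A$ acts by
$\gamma\otimes z\mapsto\gamma\gamma_\varphi^{-1}\otimes\varphi(z)$. As $\Phi$
is finite, the coinvariants are $\varinjlim\up{D_r}$, where $D_r$ is the
quotient of $\bZ G_A\otimes_{\bZ I}N$ by the relations
$$
\gamma\otimes M_r=0,\qquad \gamma\gamma_\varphi\otimes z=\gamma\otimes\varphi(z).
$$
The map $z\mapsto1\otimes z$ is a surjection $N/M_r^\Phi\to D_r$. Since $A$ is
finitely presented, \eqref{eq:agree} shows that for large $r$ the actions of
$I$ and $\Phi$ make $N/M_r^\Phi$ a $G_A$-module. Then
$\gamma\otimes z\mapsto\gamma z$ is an inverse. Thus
$$
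H_{n-1}K(G_A)=\varinjlim_r\up{(N/M_r^\Phi)},
$$
with $\up{G_A}$ acting through lifts, and all the assertions follow.
\end{proof}

\section{Transvections and finiteness of the classical Torelli group}

\begin{theorem}\label{th:main}
For $g\geq3$, the groups $\cI_g$, $\cI_{g,*}$ and $\cI_{g,1}$ are of type
$F_{g-2}$. In particular, they are finitely presented for $g\geq4$.
\end{theorem}

We first treat unipotent subgroups. Let $c$ be a nonseparating curve with Dehn
twist $T_c$, and let $t\in Q$ be the image of $T_c$. By a {\it transvection}
we mean a conjugate of $t$. The {\it complex of homologous curves} is the full
subcomplex of the curve complex spanned by the curves homologous to $c$.

For $\Sigma_g$, this complex is $(g-3)$-acyclic by Minahan \cite{Min}, and
indeed $(g-3)$-connected by Gaifullin \cite{GM}. Simple connectivity for
$g\geq4$, which is all we need beyond acyclicity, is also proved in \cite{HC}.
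The same statements hold for the complex $\mathcal C$ of homologous curves in
$\Sigma$, because the fibers of the forgetful map of curve complexes are trees
\cite{KLS}.

\begin{proposition}\label{prop:unip}
The group $\langle t\rangle$ is tame. So is the group of unipotent elements
of $Q$ preserving a complete isotropic flag.
\end{proposition}

\begin{proof}
Suppose first that $n=2$. The group $I$ is transitive on the vertices of
$\mathcal C$. Let $\mathcal S$ be the set of $x\in I$ for which $xc$ is equal
or adjacent to $c$. Macbeath's theorem \cite{Mac}, applied to the open star of
$c$, presents $I$ with generators $[x]$ for $x\in\mathcal S$ and relators
$$
r=[x][y][xy]^{-1},\qquad\text{where $c$, $xc$, $xyc$ span a simplex.}
$$
For $x\in\mathcal S$, the element $b(x)=T_cT_{xc}^{-1}$ of $I$ fixes $c$, and
$T_cxT_c^{-1}=b(x)x$. Put $\beta_x=[b(x)]$ if $xc\neq c$, and $\beta_x=1$
otherwise. Then $\theta[x]=\beta_x[x]$ defines an automorphism of the free
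group $F(\mathcal S)$ which fixes each $\beta_x$ and covers conjugation by
$T_c$. Writing $u=[x]\beta_y[x]^{-1}$, we have
$$
\theta^m(r)=\beta_x^m\,u^m\,r\,\beta_{xy}^{-m}\qquad(m\in\bZ).
$$
The twists $T_c$, $T_{xc}$, $T_{xyc}$ commute, so $[\beta_x,u]$ and
$\beta_xu\beta_{xy}^{-1}$ are trivial in $I$. Every $\theta^m(r)$ lies in the
normal closure of these two words and $r$.

We are free to choose $Y$, and we take $F$ to be free on a finite subset of
$\mathcal S$ which generates $I$ and is closed under $b$. Then
$\{\theta^{\pm1}\}$ is a system for $\langle t\rangle$. Any $z\in N$ is a
consequence of finitely many relators $r$. Its $\theta$-orbit therefore lies
in the normal closure in $F(\mathcal S)$ of finitely many words which are
trivial in $I$. Applying a retraction $F(\mathcal S)\to F$ over $I$, we see
that this orbit is small. Hence $\langle t\rangle$ is tame.

Now let $n\geq3$, and put $G'=G_{\langle t\rangle}$. Let $\sigma$ be an ordered
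simplex of $\mathcal C$ with a vertex $d$. The twist $T_d$ fixes $\sigma$ and
maps to $t$. Thus $I$ and $G'$ have the same orbits of ordered simplices, and
$G'_\sigma=I_\sigma\times\langle T_d\rangle$. The homology of
$\langle T_d\rangle$ with coefficients in $\up{(\bZ G')}$ is the
$I_\sigma$-module $\up{(\bZ I)}$, concentrated in degree zero. Therefore
$$
H_*(I_\sigma;\up{(\bZ I)})\cong H_*(G'_\sigma;\up{(\bZ G')}),
$$
and the two equivariant homology spectral sequences of $\mathcal C$ agree.
Since $\mathcal C$ is $(n-1)$-acyclic, $H_{n-1}K(I)\to H_{n-1}K(G')$ is an
isomorphism, and Lemma~\ref{lem:hom} applies.

Finally, every root subgroup of $Q$ lies in a group generated by at most three
commuting transvections, and so is tame by Lemma~\ref{lem:basic}. The
unipotent group of a flag is built by adjoining the positive root subgroups in
order of decreasing height, each normalizing the group built so far. The same
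lemma completes the proof.
\end{proof}

The next statement is proved in $\S4$ for $n=2$ and in $\S6$ for $n\geq3$.

\begin{proposition}\label{prop:six}
The standard subgroup $\Sp(6,\bZ)\leq Q$ is tame.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first show that $Q$ is tame. For a set $J$ of at most two simple roots,
let $P_J\leq Q$ be the corresponding standard parabolic subgroup, which is
finitely presented. Its unipotent radical is tame by
Proposition~\ref{prop:unip}. Its Levi subgroup is a direct product of groups
$\mathrm{GL}(m,\bZ)$ with $m\leq3$ and $\Sp(2m,\bZ)$ with $m\leq2$, each
conjugate into $\Sp(6,\bZ)$. Hence $P_J$ is tame by
Proposition~\ref{prop:six} and Lemma~\ref{lem:basic}.

The group $Q$ is transitive on complete isotropic flags in $\bQ^{2g}$, that
is, on the chambers of the rational building. This building has finite
diameter, so $Q$ is a finite product of groups $P_J$. Likewise $\up Q$ is
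transitive on the chambers of the building of $\Sp(2g)$ over the field
$\up\bQ$, and the $\up{P_J}$ are the stabilizers of the residues of rank at
most two containing the standard chamber. By a theorem of Tits \cite{Tits}, a
type-preserving chamber-transitive group on a building is the amalgam of these
stabilizers. The compatible actions of the $\up{P_J}$ on $\Omega$ therefore
extend to $\up Q$, and Lemma~\ref{lem:crit} shows that $Q$ is tame.

If $n\geq3$, then Lemma~\ref{lem:hom} and \eqref{eq:acyclic} give
$\hN=H_{n-1}K(G)=0$, so $N$ is small.

If $n=2$, then $G$ acts on $F/M$ for some small $M$. By \eqref{eq:agree}, we
may assume that the image in $G$ of each free generator $x$ acts as
conjugation by $x$. Then $N/M$ is central in $F/M$, and there is an exact
sequence of $G$-modules
$$
H_2(I;\bZ)\to N/M\to H_1(F/M;\bZ).
$$
The first term is finitely generated over $\bZ Q$ by \cite{KP}, and the last
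is finitely generated over $\bZ$. Hence $N=M_r^\Phi$ for some $r$, where
$\Phi$ consists of lifts of generators of $G$ and their inverses. Since $Q$
is tame, $N$ is small.

By induction on $n$, starting from Johnson's theorem, $\cI_{g,1}$ is of type
$F_{g-2}$. The groups $\cI_{g,*}$ and $\cI_g$ are its quotients by $\bZ$ and
by the fundamental group of the unit tangent bundle of $\Sigma_g$,
respectively. These kernels are of type $F_\infty$, so the quotients are also
of type $F_{g-2}$.
\end{proof}

\section{Relations in a subsurface and pushing subgroups}

Let $S\subset\Sigma$ be a subsurface of genus three with one boundary
component, and let $\Gamma\leq G$ be its mapping class group. Call a
homomorphism $W\to\Gamma$, $w\mapsto\bar w$, {\it admissible} if $W$ is free
of finite rank and its image $\overline W$ either lies in $I$ or is generated
by the twist on a nonseparating curve. The action $\rho$ of $\up W$ is then
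defined, by Proposition~\ref{prop:unip}.

\begin{proposition}\label{prop:loop}
Let $W_j\to\Gamma$ be admissible and $w_j\in\up{W_j}$, for $1\leq j\leq k$. If
$\bar w_1\cdots\bar w_k=1$ in $\up\Gamma$, then
$p=\rho(w_1)\cdots\rho(w_k)$ is the identity on $\hN$.
\end{proposition}

This implies Proposition~\ref{prop:six}, as follows. By Tavgen's theorem
\cite{Tav}, $\Sp(6,\bZ)$ is a finite product of cyclic groups generated by
transvections (see \cite{G26} for this form). A relation as in
Lemma~\ref{lem:crit} lifts to a product of powers of twists in $\up\Gamma$,
whose value lies in $\up{(\Gamma\cap I)}$. The group $\Gamma\cap I=\cI_{3,1}$
is finitely generated, so one further admissible factor makes the value $1$.
That factor acts on $\hN$ as an element of $\up F$, hence trivially on
$\Omega$. Thus the hypothesis of Lemma~\ref{lem:crit} holds.

\begin{proof}[Proof of Proposition~\ref{prop:loop} for $n=2$]
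Put $\widehat F=\up F/N_\infty$. By \eqref{eq:agree}, $G$ acts on $\widehat F$
through lifts, and this action agrees with $\rho$ on constant sequences. We
first show that $p$ commutes with it.

Let $U\leq G$ be a finitely presented subgroup which is normalized by $\Gamma$
and has tame image in $Q$. Each $U\rtimes W_j$ is finitely presented and has
tame image, by Lemma~\ref{lem:basic}. Naturality of $\rho$ gives
$$
\rho(w_j)\rho(u)\rho(w_j)^{-1}=\rho(\bar w_ju\bar w_j^{-1})\qquad(u\in\up U).
$$
Since $\bar w_1\cdots\bar w_k=1$, it follows that $p$ commutes with $U$.

Let $G_0$ be generated by all such subgroups $U$. Take the Lickorish generators
of $G$, the twists on curves $a_i,b_i,c_i$, where $a_i,b_i$ span the $i$-th
handle and $a_i,a_{i+1},c_i$ bound a pair of pants \cite{FM}. We may assume
that $S$ contains the first three handles and that only $c_3$ crosses
$\partial S$. The generators outside $S$ commute with $\Gamma$, so they lie in
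$G_0$.

Let $R$ be a regular neighborhood of the union of $S$ and the pair of pants
bounded by $a_3,a_4,c_3$. Capping the boundary component $a_4$ of $R$ gives a
retraction of its mapping class group onto $\Gamma$. The kernel is the
disk-pushing subgroup, isomorphic to the fundamental group of the unit tangent
bundle of $S$. It is normalized by $\Gamma$ and acts trivially on $[a_4]$ and
on $[a_4]^\perp/[a_4]$, so its image is tame by Proposition~\ref{prop:unip}.
It contains $T_{c_3}T_{a_3}^{-1}$. Hence $G=G_0\Gamma$, and $G_0$ is normal.
As $G_0$ contains a nonseparating twist, $G_0=G$.

In particular, $p$ commutes with conjugation by each free generator $x$ of
$F$, so $p(x)x^{-1}$ is central in $\widehat F$. Represent $p$ by a sequence
$(p_i)$ of endomorphisms of $F$. Since $F$ has finite rank, there is an $r$
such that, for almost all $i$, the element $p_i(x)x^{-1}$ is central in
$F/M_r$ for each generator $x$. The same then holds for all $x\in F$, and so
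$p_i$ is the identity on $[F,F]$ modulo $M_r$.

The image of $N$ in $F/[F,F]$ is finitely generated, so $N\subset[F,F]M_s$ for
some $s$. Every element of $\hN$ is thus represented in $\up{[F,F]}$ and is
fixed by $p$.
\end{proof}

\section{A complex of subsurfaces of genus three}

For $n\geq3$, generation by pushing subgroups must be replaced by the
acyclicity of a complex.

Let $\Sigma'$ be a compact connected oriented surface of genus $g'$, with
distinct points $b,b'\in\partial\Sigma'$. Let $\nu\in\{1,2\}$ be the number of
boundary components containing them, and put $d(\Sigma')=g'+\nu-1$. Consider
isotopy classes of systems of arcs from $b$ to $b'$ with disjoint interiors
and connected complement. They form a simplicial complex which is
$(2g'+\nu-3)$-connected, by Harer \cite{Harer} (see \cite[\S4]{Wahl}). A
system is {\it ordered} if its arcs occur in the same order from left to right
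at both ends. Let $O(\Sigma')$ be the subcomplex of ordered systems.

The following proof is the one for the ordered complex in \cite[\S4]{Wahl},
with one degree gained when $\nu=2$.

\begin{lemma}\label{lem:ordered}
The complex $O(\Sigma')$ is $(d(\Sigma')-2)$-connected.
\end{lemma}

\begin{proof}
We use induction on $-\chi(\Sigma')$; there is nothing to prove if $d=0$. Call
a system {\it bad} if its leftmost arcs at $b$ and at $b'$ differ. A system is
ordered exactly when it has no bad face, and a union of bad faces is bad.

Let $\sigma$ be bad. A system in its link creates no new bad face exactly when
it is ordered and lies to the left of $\sigma$ at both ends. These systems
form $O(\Sigma'-\sigma)$, where the cut surface is marked by the leftmost
copies of $b,b'$. By the bad simplex argument \cite[\S2.1]{HV}, it suffices
that this complex be $(d(\Sigma')-2-\dim\sigma)$-connected. By induction, we
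need only
$$
d(\Sigma'-\sigma)\geq d(\Sigma')-\dim\sigma .
$$

Each of the $\dim\sigma+1$ cuts lowers $d$ by at most one, because a cut which
lowers the genus cannot merge boundary components. Cut first along the arc
$\alpha$ leftmost at $b$, and next along the arc $\alpha'$ leftmost at $b'$.
After the first cut, the marked points lie on one boundary component. If
$\nu=1$, then $\alpha'$ joins two different components, and the second cut
preserves the genus. If $\nu=2$, then the ends of $\alpha'$ separate the marked
points on their component. The second cut then lowers the genus and puts them
on different components. In both cases the second cut preserves $d$.
\end{proof}

Choose an interval in $\partial\Sigma$ containing twelve points in the order
$$
b_1,b_2,b_1',b_2',\quad b_3,b_4,b_3',b_4',\quad b_5,b_6,b_5',b_6'.
$$
Let $X_m$ be the poset, under inclusion, of isotopy classes of arc systems
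$\sigma=\sigma_1\cup\cdots\cup\sigma_m$ with connected complement, where
$\sigma_i$ is a nonempty ordered system from $b_i$ to $b_i'$. It is the face
poset of a complex whose cells are products of simplices, and $\sigma$ has
dimension $e=\sum(|\sigma_i|-1)$. The group $G$ acts on $X=X_6$.

\begin{proposition}\label{prop:X}
The poset $X$ is $(g-4)$-acyclic.
\end{proposition}

\begin{proof}
The fiber of $X_m\to X_{m-1}$ over an interior point of an $e$-cell $\sigma$
is $O(\Sigma-\sigma)$, with marked points $b_m,b_m'$. If $m=2l-1$, the cut
surface has genus $g-l+1-e$ and $\nu=1$. If $m=2l$, it has genus $g-l-e$ and
$\nu=2$. Since $l\leq3$, we have $d\geq g-2-e$, so the fiber is
$(g-4-e)$-connected. Filtering by the skeleta of $X_{m-1}$ shows that the map
is an isomorphism on homology through degree $g-4$. Finally, $X_0$ is a point.
\end{proof}

For $\sigma\in X$, let $R_\sigma$ be a regular neighborhood of the union of
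$\sigma$ and the interval, and let $\Gamma_\sigma\leq G$ be its mapping class
group. We may take $S=R_v$ for a minimal element $v\in X$.

Each pair of consecutive arcs in some $\sigma_i$ gives a boundary component of
$R_\sigma$. Capping these $e$ components makes the arcs of each $\sigma_i$
parallel. The capped surface is then identified with $S$, uniquely up to
isotopy, by fixing the interval and matching the arcs. We obtain surjections
$\mu_\sigma:\Gamma_\sigma\to\Gamma$, with kernels $B_\sigma$, which have the
following properties.
\begin{enumerate}
\item The map $\mu_v$ is the identity. If $\sigma\leq\tau$, then
$\Gamma_\sigma\leq\Gamma_\tau$ and $\mu_\tau$ extends $\mu_\sigma$.
\item For $\gamma\in G$, we have
$\Gamma_{\gamma\sigma}=\gamma\Gamma_\sigma\gamma^{-1}$ and
$\mu_{\gamma\sigma}(\gamma x\gamma^{-1})=\mu_\sigma(x)$.
\item The group $B_\sigma$ is of type $F_\infty$.
\item If $W\to\Gamma$ is admissible, then the images of $B_\sigma$ and
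$\mu_\sigma^{-1}(\overline W)$ in $Q$ are tame and polycyclic.
\end{enumerate}
The first two follow from the construction. For (3), $B_\sigma$ is an iterated
extension of fundamental groups of unit tangent bundles of bordered surfaces.

For (4), the capped curves span an isotropic summand $L\subset H$, and
$B_\sigma$ acts trivially on $L$ and on $L^\perp/L$. Its image is thus
nilpotent and tame, by Proposition~\ref{prop:unip}. A minimal element below
$\sigma$ gives a section of $\mu_\sigma$ induced by an embedding of $S$. So the
image of $\mu_\sigma^{-1}(\overline W)$ is obtained by adjoining at most one
normalizing transvection, and Lemma~\ref{lem:basic} applies.

\section{The higher skeleta}

We now prove Proposition~\ref{prop:loop} for $n\geq3$. We construct two closed
chains of homology isomorphisms and a map from the first to the second. Going
around the first gives the identity, and going around the second detects $p$.

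Let $\sigma\in X$. For $0\leq j\leq k$, choose $\gamma_j\in\up{\Gamma_\sigma}$
with $\mu_\sigma(\gamma_j)=\bar w_1\cdots\bar w_j$. For $j\geq1$, put
$$
\Delta^j_\sigma=\{(x,w)\in\Gamma_\sigma\times W_j:\mu_\sigma(x)=\bar w\}
\ \leq\ G\times W_j .
$$
Define complexes, indexed by $\alpha=0,\frac12,1,\ldots,k$, by
\begin{align*}
K^j_\sigma&=\gamma_jK(B_\sigma),&
K^{j-1/2}_\sigma&=\gamma_{j-1}K(\Delta^j_\sigma),\\
L^j_\sigma&=\gamma_jK(IB_\sigma),&
L^{j-1/2}_\sigma&=\gamma_{j-1}K\bigl(I\mu_\sigma^{-1}(\overline W_j)\bigr).
\end{align*}
Here $K^{j-1/2}_\sigma$ lies in $\up{E(G\times W_j)}$, and the others lie in
$\up{E(G)}$. They do not depend on the choice of the $\gamma_j$, which are
unique up to $\up{B_\sigma}$. The hypothesis $\bar w_1\cdots\bar w_k=1$ gives
$K^k_\sigma=K^0_\sigma$ and $L^k_\sigma=L^0_\sigma$.

The maps $x\mapsto(x,1)$ and $x\mapsto(x,w_j)$ on vertices give the upper row
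of a commutative diagram
$$
\begin{array}{ccccc}
K^{j-1}_\sigma&\longrightarrow&K^{j-1/2}_\sigma&\longleftarrow&K^j_\sigma\\
\downarrow&&\downarrow&&\downarrow\\
L^{j-1}_\sigma&\longrightarrow&L^{j-1/2}_\sigma&\longleftarrow&L^j_\sigma .
\end{array}
$$
The middle vertical map is projection to $G$, and the remaining maps are
inclusions. By property (3) and \eqref{eq:acyclic}, each augmentation
$K^\alpha_\sigma\to\up\bZ$ is a quasi-isomorphism. By property (4),
\eqref{eq:acyclic} and Lemma~\ref{lem:hom}, the maps in the lower row are
isomorphisms on homology through degree $n-1$. So is the inclusion
$K(I)\subset L^0_\sigma$.

By properties (1) and (2), all these complexes increase with $\sigma$, and
$xK^\alpha_\sigma=K^\alpha_{x\sigma}$ for $x\in G$. The complex
$L^\alpha_\sigma$ depends only on the $I$-orbit of $\sigma$, and it is a left
module over $\Lambda=\up{(\bZ I)}$. Form the total complexes
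$$
C^\alpha=\bigoplus_{\sigma_0<\cdots<\sigma_q}K^\alpha_{\sigma_0},\qquad
\cL^\alpha=\bigoplus_{(\sigma_0<\cdots<\sigma_q)\bmod I}L^\alpha_{\sigma_0},
\qquad
\cK^\alpha=\Lambda\otimes_{\bZ I}\bigl(E(I)\otimes_\bZ C^\alpha\bigr).
$$
Augmenting $E(I)$ and multiplying by $\Lambda$ defines chain maps
$\cK^\alpha\to\cL^\alpha$. They give a map between the closed chains
\begin{gather*}
\cK^0\to\cK^{1/2}\leftarrow\cK^1\to\cdots\leftarrow\cK^k=\cK^0,\\
\cL^0\to\cL^{1/2}\leftarrow\cL^1\to\cdots\leftarrow\cL^k=\cL^0 .
\end{gather*}

The functor $\Lambda\otimes_{\bZ I}(E(I)\otimes_\bZ-)$ is exact, since
$\Lambda$ is torsion-free. The augmentations therefore give compatible
quasi-isomorphisms from all the $\cK^\alpha$ to one complex, namely the one
obtained by replacing each $K^\alpha_\sigma$ with $\up\bZ$. So going around the
first chain induces the identity on $H_{n-1}\cK^0$.

Each arrow of the second chain is an isomorphism on $H_{n-1}$, as one sees by
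truncating the $L^\alpha_\sigma$ above degree $n-1$. Going from right to left,
we obtain an automorphism $p'$ of $H_{n-1}\cL^0$ which fixes the image of
$H_{n-1}\cK^0$.

At the base element $v$ we have $B_v=1$, so
$$
L^j_v=\gamma_jK(I),\qquad L_v^{j-1/2}=\gamma_{j-1}K(I\overline W_j).
$$
By Lemma~\ref{lem:hom}, passing from $j$ to $j-1$ takes $\gamma_jz$ to
$\gamma_{j-1}\rho(w_j)z$, for $z\in\hN$. Hence the map
$$
\iota:\hN=H_{n-1}L^0_v\to H_{n-1}\cL^0
$$
satisfies $p'\iota=\iota p$. The following lemma therefore shows that $p=1$,
which completes the proofs of Proposition~\ref{prop:loop} and
Theorem~\ref{th:main}.

\begin{lemma}
The map $\iota$ is injective, and its image lies in the image of
$H_{n-1}\cK^0$.
\end{lemma}

\begin{proof}
Let $C$ be the chain complex of the order complex of $X$, with coinvariants
$C_I$. The inclusions $K(I)\subset L^0_\sigma$ identify $H_{n-1}\cL^0$ with
$H_{n-1}(C_I\otimes K(I))$. Since $X$ is connected, the K\"unneth formula and
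\eqref{eq:acyclic} give
$$
H_{n-1}\cL^0=\hN\oplus H_{n-1}(C_I\otimes\up\bZ).
$$
The two projections are induced by the augmentations of $C_I$ and of $K(I)$,
and $\iota$ is the inclusion of the first summand.

The inclusions of the constant sequences $E(G)\subset K^0_\sigma$ give a map
from the equivariant homology $H^I_{n-1}(X;\Lambda)$ to $H_{n-1}\cK^0$, and
hence to this direct sum. Its first component is the natural map to
$H_{n-1}(I;\Lambda)=\hN$. Its second component factors through
$H^I_{n-1}(X;\up\bZ)$.

Let $\Lambda_0$ be the kernel of the augmentation $\Lambda\to\up\bZ$. It now
suffices to show that both maps
$$
H^I_{n-1}(X;\Lambda_0)\to H_{n-1}(I;\Lambda_0)\to H_{n-1}(I;\Lambda)
$$
are onto. The first is onto because $X$ is $(n-2)$-acyclic, by
Proposition~\ref{prop:X}. For the second, $H_{n-1}(I;\bZ)$ is finitely
generated, so
$$
H_{n-1}(I;\up\bZ)=H_{n-1}(I;\bZ)\otimes\up\bZ=\up{H_{n-1}(I;\bZ)}.
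$$
An element of $\hN$ is represented by a sequence in $N$, and each term of this
sequence is a boundary in the universal cover of $K(I,1)$. Its image in
$H_{n-1}(I;\up\bZ)$ is therefore zero, as required.
\end{proof}

\section{Finiteness of the higher Torelli groups}

Let $I_1=I$ and $I_{j+1}=[I,I_j]$ be the lower central series. The $k$-th
Torelli group contains $I_k$, and likewise for the closed and pointed
surfaces.

\begin{theorem}\label{th:higher}
Let $k,n\geq2$ and $g\geq(n+1)(2k-1)-1$. Every subgroup of $\cI_g$,
$\cI_{g,*}$ or $\cI_{g,1}$ containing the $k$-th term of the lower central
series is of type $F_n$. In particular, the $k$-th Torelli groups are finitely
presented for $g\geq6k-4$.
\end{theorem}

The use of $\Sigma$-invariants here goes back to \cite{EH}, and the Zariski
density argument below is that of \cite{CEP}. Let $D$ be of type $F_n$. The
invariants $\Sigma^2(D)$ and $\Sigma^n(D;\bZ)$ are $\mathrm{Aut}(D)$-invariant
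sets of nonzero characters $\chi:D\to\bR$, with the following properties.
\begin{enumerate}
\item[(a)] If every nonzero character lies in both sets, then $[D,D]$ is of
type $F_n$ \cite{BR,Renz}.
\item[(b)] If the homology of $D$ with coefficients in the Novikov ring of
$\chi$ vanishes through degree $n$, then $\chi\in\Sigma^n(D;\bZ)$ \cite{Bieri}.
\item[(c)] Suppose a group acts cocompactly on a simply connected complex with
finitely generated abelian cell stabilizers. Then any character which is
nonzero on every stabilizer lies in its $\Sigma^2$ \cite{Mei,MMV}.
\item[(d)] If $\widetilde D\to D$ is a split surjection of finitely presented
groups and $\chi$ pulls back into $\Sigma^2(\widetilde D)$, then
$\chi\in\Sigma^2(D)$ \cite{Mei}.
\end{enumerate}

Put $V_j=(I_j/I_{j+1})\otimes\bR$. By Johnson \cite{J85}, $V_1$ is the third
exterior power of $H\otimes\bR$. The $Q$-module $V_j$ is a quotient of
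$V_1^{\otimes j}$.

\begin{lemma}\label{lem:support}
For $g\geq\max(3,2j)$, the space $V_j$ is spanned by the elements $f_*(y)$,
where $f:\Sigma_{2j,1}\to\Sigma$ is an orientation-preserving embedding and
$y$ lies in the $j$-th lower central subgroup of $\cI_{2j,1}$.
\end{lemma}

\begin{proof}
The space $V_1$ is spanned by bounding pair maps of genus one. By induction,
$V_{j+1}$ is spanned by the brackets $[f_*(y),x]$ with $x\in V_1$. Given $f$,
write $\Sigma$ as a boundary connected sum of $g$ handles, of which the first
$2j$ form the image of $f$. Then $V_1$ is spanned by elements $x$ of $I$
supported on three of these handles. If all three lie outside the first $2j$,
the bracket vanishes. Otherwise both of its entries are supported on one
subsurface made of $2j+2$ handles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:higher}]
The group $I_1$ is of type $F_n$ by Theorem~\ref{th:main}. Suppose that $D=I_j$
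is of type $F_n$, where $j<k$. Put $h=2j$, and let $\chi\neq0$ be a character
of $D$ vanishing on $I_{j+1}$. We show that $\chi$ lies in both invariants.
This suffices, because the theorems of \cite{BR,Renz} give (a) in the following
relative form: a subgroup containing $[D,D]$ is of type $F_n$ if every nonzero
character vanishing on it lies in both sets.

By Lemma~\ref{lem:support}, choose $y$ with $\chi(f_*(y))\neq0$ for some $f$.
Consider the complex whose simplices are sets of isotopy classes of disjoint
orientation-preserving embeddings $\Sigma_{h,1}\to\Sigma$. It is
$\frac{g-2h-1}{h+1}$-connected by \cite[Theorem~D]{P23}, hence
$(n-1)$-connected. Let $Z$ be obtained from it by identifying $f$ with
$f\circ y$ for all $f$. Adjacency depends only on images, so $Z$ is a retract
of this complex and is also $(n-1)$-connected.

A vertex $u=[f]$ of $Z$ determines $y_u=f_*(y)\in D$, which fixes $u$ and all
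its neighbors. For a simplex $\sigma$, let $A_\sigma$ be the abelian group
generated by the $y_u$ with $u\in\sigma$. Let $Z'$ be the homotopy colimit,
over the simplices of $Z$, of the contractible complexes of ordered tuples in
$A_\sigma\backslash D$. Then $Z'\simeq Z$, and $D$ acts on $Z'$ by left
multiplication. A cell of $Z'$ is a chain $\sigma_0<\cdots<\sigma_q$ together
with a tuple of cosets of $A_{\sigma_0}$, and its stabilizer is exactly
$A_{\sigma_0}$.

Let $\mathcal E$ be the universal cover of the finite $n$-skeleton of a
$K(D,1)$. There is an equivariant map $\mathcal E\to Z'$, and its image lies
in a connected cocompact subcomplex $Z_0$. The cells of $Z_0$ involve finitely
many $D$-orbits of vertices of $Z$, represented by $u_1,\ldots,u_l$.

The $y_{u_i}$ are conjugate in $G$ to $f_*(y)$. Each function
$q\mapsto\chi(q\cdot y_{u_i})$ on $Q$ is therefore a nonzero polynomial
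function. Since $Q$ is Zariski dense in the irreducible variety $\Sp(2g)$,
there is a $q$ at which none of them vanishes. After changing $\chi$ by an
automorphism of $D$, we may thus assume that it is nonzero on every cell
stabilizer of $Z_0$.

If $a$ lies in such a stabilizer and $\chi(a)\neq0$, then $1-a$ is invertible
in the Novikov ring and acts as zero on the homology of the stabilizer. Hence
the equivariant Novikov homology of $Z_0$ vanishes. Because of the map
$\mathcal E\to Z_0$, it surjects onto that of $D$ through degree $n$. By (b),
$\chi\in\Sigma^n(D;\bZ)$.

Let $\widetilde D$ be the group of pairs consisting of an element of $D$ and a
lift of its action to the universal cover of $Z_0$. It acts cocompactly with
the same stabilizers, so it is finitely presented. Since $\mathcal E$ is simply
connected, the map $\mathcal E\to Z_0$ lifts, and this gives a section
$D\to\widetilde D$. By (c) and (d), $\chi\in\Sigma^2(D)$.

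By induction, $I_k$ is of type $F_n$. So is any subgroup of $I$ containing it,
because $I/I_k$ is polycyclic. The other two cases follow by taking preimages
in $I$ and dividing by a kernel of type $F_\infty$, as in $\S3$.
\end{proof}

\section{Concluding remarks}

The dual fat graph complex of Torelli space in \cite{MP} is a
$K(\cI_{g,*},1)$. Take any finite connected subgraph of it which carries
generators of $\cI_{g,*}$. For $g\geq4$, Theorem~\ref{th:main} says that all
relations among its loops follow from finitely many pentagon and commutativity
cells. Our proof does not list these cells, and it would be desirable to have
an explicit presentation.

We have not decided whether $\cI_3$ is finitely presented. The hypothesis
$g\geq4$ is essential to the argument in two places. It makes the complex of
homologous curves simply connected, and it provides a subsurface of smaller
genus whose Torelli group is finitely generated.

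Finally, $H_{2g-3}(\cI_g;\bZ)$ is not finitely generated \cite{G24}. The largest
$n$ for which $\cI_g$ is of type $F_n$ therefore satisfies
$g-2\leq n\leq 2g-4$, and its exact value remains open.

\end{document}
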